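# Anosov flows on hyperbolic 3–manifolds: finiteness

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed oriented hyperbolic 3–manifold. We prove that $M$ carries only finitely many Anosov flows up to orbit equivalence. The same holds for pseudo-Anosov flows whose singular orbits have hyperbolic complement. An Anosov flow is tangent to a positive contact structure $\xi_+$ and to a negative contact structure $\xi_-$, and we show that their two isotopy classes, taken separately, determine the flow. The proof compares two representatives $X_+, X_-$ of one knot type, Legendrian for $\xi_+$ and $\xi_-$ respectively, by means of a foliated annulus.

## 1 Introduction

### 1.1 The problem

Let $M$ be a closed oriented 3–manifold. A smooth nonsingular flow $\phi$ on $M$ is *Anosov* if its normal bundle splits into invariant line bundles $E^s\oplus E^u$, the first exponentially contracted and the second exponentially expanded. A *pseudo-Anosov* flow is allowed, in addition, a link $\Sigma$ of *singular orbits*, along which the stable and unstable foliations have $p\geq 3$ prongs. We regard Anosov flows as the case $\Sigma=\emptyset$. Two flows are *equivalent* if a homeomorphism isotopic to the identity takes the unoriented orbits of one to those of the other.

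The *finiteness conjecture* asserts that a closed 3–manifold carries only finitely many Anosov flows, and more generally pseudo-Anosov flows, up to homeomorphisms taking orbits to orbits (compare [Ki, Problem 3.53]). Here is some of what is known.

1. Plante [Pl] and Ghys [Gh] classified Anosov flows on torus bundles and on circle bundles.
2. There is no bound independent of $M$. This was shown by Béguin, Bonatti and Yu [BBY], and for hyperbolic manifolds by Bowden and Mann [BoM].
3. Barthelmé, Bowden and Mann [BaM] proved finiteness for Anosov Reeb flows. By a theorem of Marty [Ma], this covers all skew $\mathbb R$–covered flows.
4. Zung [Zu] and Chaidez and Pan [CP] proved finiteness for certain pseudo-Anosov flows of Reeb type. We also recall an announcement by Barthelmé, Tsang and Zung concerning flows without perfect fits.

To our knowledge, the case of arbitrary Anosov flows on a hyperbolic manifold has remained open. Two theorems suggest a line of attack. Let $\mathcal P(\phi)\subset\pi_1M$ be the set of elements which are freely homotopic to a nonzero multiple of a closed orbit.

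**Theorem 1** (Barthelmé, Frankel and Mann [BFM]). *Pseudo-Anosov flows $\phi,\phi'$ on a closed hyperbolic 3–manifold are equivalent if and only if $\mathcal P(\phi)=\mathcal P(\phi')$.*

**Theorem 2** (Colin, Giroux and Honda [CGH]). *Let $Y$ be a compact oriented 3–manifold, and consider cooriented tight contact structures on $Y$.*

*(a) If $Y$ is closed and atoroidal, they form finitely many isotopy classes.*

*(b) Those which have a prescribed germ along a convex boundary, and have Giroux torsion zero, form finitely many classes up to diffeomorphisms fixing the boundary.*

What is needed is a way to read $\mathcal P(\phi)$ from contact structures. For a Reeb flow contact homology does this, and that is the method behind (3). A general Anosov flow is not equivalent to a Reeb flow.

Our method has a loose parallel in the work of Birman and Menasco on Markov's theorem without stabilization [BiM]. They compare two representatives $X_+,X_-$ of a knot type through a foliated annulus, and they read from its leaves where stabilization is needed. Related arguments led Dynnikov and Prasolov [DP] and LaFountain and Menasco [LM] to the Jones conjecture. In [DP] the two representatives are Legendrian for contact structures of opposite signs.

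We make the same comparison in the presence of a flow. Our annulus is a quotient of the orbit space, so that $X_+$ and $X_-$ project to it instead of bounding it. The leaves that matter are those which run from one end to the other, the counterparts of the $s$–arcs of [BiM].

### 1.2 Contact pairs and balanced knots

From now on $M$ is hyperbolic. Put $N=M\setminus\Sigma$. Mitsumatsu [Mi] and Eliashberg and Thurston [ET] observed that an Anosov flow lies in the intersection of two transverse contact structures $\xi_+$ and $\xi_-$, of opposite signs. The construction also works on $N$ for a pseudo-Anosov flow (Section 2.2). We call $(\xi_+,\xi_-)$ a *contact pair* for $\phi$.

Let $\widehat N$ be a finite cover of $N$ on which $E^s$ and $E^u$ are orientable. The cover associated to $H_1(N;\mathbb Z/2)$ will do for all flows at once. Let $\widetilde N$ be the universal cover.

A knot $K\subset\widehat N$ is *balanced* if it has a $\xi_+$–Legendrian representative $X_+$ and a $\xi_-$–Legendrian representative $X_-$ which are isotopic as framed knots, each carrying its contact framing.

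The knot $K$ is *straight* if it represents an element $g\neq 1$ of $\pi_1\widehat N$, and its closed lift to $\widetilde N/\langle g\rangle$ has a complement with fundamental group $\mathbb Z^2$. This property does not involve the flow.

We will see that closed orbits are straight and balanced. The heart of the paper is a converse, up to homotopy.

### 1.3 Statement of results

**Theorem 3** (The contact pair determines the flow). *Let $\phi,\phi'$ be smooth pseudo-Anosov flows on a closed oriented hyperbolic 3–manifold, with the same (possibly empty) singular link. Let $(\xi_+,\xi_-)$ and $(\xi'_+,\xi'_-)$ be contact pairs for them, lifted to a common cover $\widehat N$ as above. If $\xi'_+$ is isotopic to $\xi_+$ and $\xi'_-$ is isotopic to $\xi_-$, then $\phi$ and $\phi'$ are equivalent.*

**Theorem 4** (Finiteness). *Let $M$ be a closed oriented hyperbolic 3–manifold. Up to equivalence:*

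*(a) $M$ carries only finitely many Anosov flows.*

*(b) $M$ carries only finitely many pseudo-Anosov flows whose singular link has hyperbolic complement.*

**Remark 1.3.1.** The two isotopies in Theorem 3 are unrelated. The contact structures need not stay transverse while they move. This is what allows us to apply Theorem 2 to each of them separately. ◇

**Remark 1.3.2.** Let $n_+$ and $n_-$ be the numbers of isotopy classes of positive and negative coorientable tight contact structures on $M$. The proof shows that there are at most $n_+n_-$ equivalence classes of Anosov flows on $M$ with orientable foliations. ◇

**Remark 1.3.3.** Part (a) settles the conjecture for Anosov flows on closed oriented hyperbolic manifolds. We do not prove it for toroidal manifolds, or for pseudo-Anosov flows whose singular link has an essential torus in its complement. The obstacle is described in Section 6. ◇

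### 1.4 Plan of the paper

In Section 2 we construct the contact pair and identify each of its members with a space of contact elements of the orbit space. Section 3 contains no dynamics. It proves an inequality for Legendrian knots lying over an annulus, and analyzes the case of equality. In Section 4 we associate a foliated annulus to every homotopy class outside $\mathcal P(\phi)$, and conclude that such a class contains no straight balanced knot. Theorems 3 and 4 are proved in Section 5. Section 6 lists open problems.

**Conventions.** Contact structures are called isotopic if a diffeomorphism isotopic to the identity takes one to the other. No support condition is imposed. The twisting of a Legendrian knot is always measured with the orientation induced by its own contact structure, so that stabilization lowers it. The symbol ◇ closes a remark.

## 2 Getting started

### 2.1 The orbit space

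We use the following standard facts about a pseudo-Anosov flow $\phi$ on the hyperbolic manifold $M$.

**(F1)** [Ba, F1, FM] The orbit space $\mathcal O$ of the lifted flow on $\widetilde M$ is a plane, and $\widetilde M\to\mathcal O$ is a trivial $\mathbb R$–bundle. The group $\pi_1M$ acts on $\mathcal O$, preserving its orientation and two transverse singular foliations. Each leaf is a properly embedded line or a union of finitely many prongs at one singular point. A leaf meets a small nonsingular foliation chart in at most one plaque. An element $g\ne1$ lies in $\mathcal P(\phi)$ if and only if it fixes a point of $\mathcal O$, and if and only if it preserves a leaf.

**(F2)** [F2, F3] Since $\pi_1M$ contains no $\mathbb Z^2$, neither foliation of $\mathcal O$ has an infinite family of pairwise non-separated leaves.

**(F3)** The flow is transitive [Mo], and is therefore equivalent to a *smooth* pseudo-Anosov flow [Sh, AT]. Such a flow is smooth and uniformly hyperbolic on $N$. Near each singular orbit it agrees with the following model, by an orbit equivalence which is bi-Lipschitz, is smooth off the orbit, and respects the stable and unstable foliations.

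For the model, glue $2p$ quadrants cyclically to form a cone $C_p$, with coordinates $(u,s)$ defined up to a common sign. Take the flow $\partial_t$ on $C_p\times\mathbb R$, with the metric
$$\lambda^{2t}du^2+\lambda^{-2t}ds^2+dt^2,\qquad \lambda>1 .$$
Identify $(u,s,t+1)$ with $(\rho(\lambda u,\lambda^{-1}s),t)$, where $\rho$ is a rotation permuting the prongs.

We assume from now on that our flows are smooth, and are parametrized near $\Sigma$ as in the model. The stable prongs meet the boundary of a tubular neighborhood of $\Sigma$ in a multicurve $d$, the *degeneracy curves*.

By Brouwer's theorem, an orientation-preserving homeomorphism of the plane which has a periodic point has a fixed point. So (F1) gives
$$g^k\in\mathcal P(\phi)\ \text{ for some } k\neq0\quad\Longrightarrow\quad g\in\mathcal P(\phi).\tag{2.1}$$

Let $\mathcal O^\circ$ be $\mathcal O$ with its singular points removed, and let $P$ be the universal cover of $\mathcal O^\circ$. Then $P$ is a smooth plane, it is the orbit space of the flow on $\widetilde N$, and $\pi\colon\widetilde N\to P$ is a trivial $\mathbb R$–bundle. The plane $P$ carries two nonsingular foliations $\mathcal F^s,\mathcal F^u$, whose leaves are $C^1$ curves tangent to $E^s,E^u$. We orient both. The group $\pi_1\widehat N$ preserves these orientations. In the Anosov case $P=\mathcal O$.

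### 2.2 The basic construction

**Proposition 2.2.1.** *There are smooth contact structures $\xi_+$ (positive) and $\xi_-$ (negative) on $N$ with the following properties.*

1. *Both contain the flow direction. In the normal bundle $E^s\oplus E^u$, one of them projects to a line in the first and third open quadrants, and the other to a line in the second and fourth.*
2. *Near a singular orbit they are the kernels of $\lambda^t du\pm c\lambda^{-t}ds$, for a constant $c>0$.*

*Proof.* This is the construction of [Mi, ET], with attention to the ends of $N$. Choose continuous norms on $E^s$ and $E^u$ which are the model norms near $\Sigma$. If a line $L$ is spanned by $v^u+v^s$, with both terms nonzero, put $\sigma(L)=\log(|v^u|/|v^s|)$. For a line at the point $x$ we have
$$\sigma(D\phi_tL)=\sigma(L)+h(x,t),$$
where $h$ is a continuous additive cocycle. By hyperbolicity there is $T>0$ with $h(x,T)\geq1$ for all $x\in N$.

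At each $x$ there are two lines $L(x)$, one in each pair of quadrants, with
$$\sigma(L(x))=-\frac1T\int_0^Th(x,\tau)\,d\tau .$$
The orientation of $M$ distinguishes the two pairs of quadrants globally, so we obtain two continuous line fields. For each of them the cocycle identity gives
$$\sigma\big(D\phi_{-t}L(\phi_tx)\big)=-\frac1T\int_t^{t+T}h(x,\tau)\,d\tau .$$
The derivative in $t$ is $-h(\phi_tx,T)/T<0$. Thus the two line fields turn with nonzero speed along the orbits, in opposite senses. Near $\Sigma$ we have $h(x,\tau)=2\tau\log\lambda$ for $0\le\tau\le T$, so there they are smooth and have the form (2).

On the remaining compact set, mollify their angle functions in finitely many flow boxes and patch with a partition of unity. This approximates both the line fields and their derivatives along the flow. The resulting smooth line fields therefore stay in their quadrants and still turn with nonzero speed. Their preimages in $TN$ are the required contact structures. ∎

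For a surface $F$, let $S^*F$ be the space of cooriented tangent lines, that is, of nonzero covectors up to positive multiples. It has a canonical contact structure.

On $\widehat N$, coorient $\xi_+$ and $\xi_-$ by covectors which are positive on $E^s$. Property (1) then says:
$$\text{on } E^u \text{ the covectors of } \xi_+ \text{ and of } \xi_- \text{ have constant, opposite signs.}\tag{2.2}$$

**Proposition 2.2.2.** *The maps*
$$j_\pm\colon(\widetilde N,\xi_\pm)\to S^*P,\qquad x\mapsto d\pi(\xi_\pm(x)),$$
*are $\pi_1\widehat N$–equivariant contact embeddings which take orbits into fibers. In particular $\xi_+$ and $\xi_-$ are tight on $\widehat N$.*

*Proof.* Along an orbit the line $d\pi(\xi_\pm)$ turns with nonzero speed and stays in one pair of quadrants. So $j_\pm$ is an injective local diffeomorphism. It is equivariant and contact by definition. Finally, $S^*\mathbb R^2$ is tight by Bennequin's theorem, and an overtwisted disc in $\widehat N$ would lift to $\widetilde N$. ∎

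### 2.3 A key example

The mechanism can be seen in the plane with its horizontal and vertical foliations. By Proposition 2.2.2, Legendrian curves for one structure project to fronts of positive slope, and those for the other to fronts of negative slope.

Let $g$ be translation by $(1,1)$. The diagonal is an invariant front of positive slope with no cusps. An invariant front of negative slope has to zigzag. This suggests that the second structure requires a stabilization, so that the two contact framings cannot agree.

If instead $g(u,s)=(\lambda u,\lambda^{-1}s)$, the orbit over the origin is Legendrian for both structures, with the same framing.

A general front has crossings as well as cusps, and crossings can raise the twisting. The next section shows that they cannot make up the loss.

## 3 Legendrian knots over an annulus

### 3.1 Sectors and their cores

Let $A$ be an open annulus. A *sector* over $A$ is the image $V$ of a smooth embedding $A\times\mathbb R\to S^*A$ which covers the identity of $A$. It is an open solid torus.

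A *standard core* is a section of $V$ over an embedded essential circle in $A$, framed by the fiber direction. Any two standard cores are isotopic as framed unoriented knots. Let $r(V)$ be the number of full turns which the covector of a standard core makes relative to the tangent of the circle. Only $|r(V)|$ will matter.

A *core* is a knot in $V$ isotopic to a standard core. For a Legendrian core $X$, let $\operatorname{tw}(X)\in\mathbb Z$ be its contact framing relative to the standard framing.

**Proposition 3.1.1.** *Every Legendrian core $X$ of a sector $V$ satisfies $\operatorname{tw}(X)\le-|r(V)|$.*

*Proof.* We use a theorem of Kanda [Ka]. Give $T^3=S^*T^2$ the contact structure $\ker(\cos\theta\,dx+\sin\theta\,dy)$. If a Legendrian knot is isotopic to a linear curve of primitive class $(a,b,c)$, then its twisting relative to the linear framing is at most $-|c|$.

Embed $A$ in $T^2$ as a neighborhood of the circle $y=0$. A standard core over that circle is isotopic, within the torus $y=0$ of $T^3$, to a linear curve of class $(1,0,\pm r(V))$. Its standard framing is the framing given by this torus. ∎

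### 3.2 The case of equality

A *crossing line* in $A$ is an oriented, properly embedded $C^1$ line which runs from one end of $A$ to the other. It is *positive* for $V$ if every covector of $V$ over it is positive on its tangent vector.

**Proposition 3.2.1.** *Suppose that a sector $V$ has a Legendrian core $X$ with $\operatorname{tw}(X)=0$. Then all crossing lines which are positive for $V$ start at the same end of $A$.*

The proof uses three results about the jet space $J^1S^1$. We write $j^1f$ for the 1–jet of a function $f$ on $S^1$.

**(J1)** (Ding and Geiges [DG]) Suppose that a Legendrian link is smoothly isotopic to $j^10\sqcup j^11$, and that both components have Thurston–Bennequin invariant zero. Then it is Legendrian isotopic to $j^10\sqcup j^11$ or to $j^10\sqcup j^1(-1)$.

**(J2)** (Chekanov [Ch]) A Legendrian knot which is Legendrian isotopic to $j^10$ has a generating family $F(q,\eta)$ on $S^1\times\mathbb R^k$ which is quadratic at infinity. After adding a quadratic form in new variables, $F$ extends to a continuous path of such families along any Legendrian isotopy.

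**(J3)** (Viterbo [Vi]) Let $G(q,\eta)$ differ from a nondegenerate quadratic form $Q(\eta)$ by a $C^1$–bounded function. Minimax over the point class and the fundamental class of $S^1$ gives critical values $c_0(G)\le c_1(G)$. They are 1–Lipschitz in the uniform norm, and are unchanged by adding a nondegenerate quadratic form in new variables. If $G=f(q)+Q(\eta)$, they are $\min f$ and $\max f$.

The use of these critical values to order the components of a link comes from Traynor [Tr]. Their monotonicity is used in a similar way in [CFP] and [CN].

*Proof of Proposition 3.2.1.* After a small Legendrian isotopy, the front of $X$ in $A$ is an embedded curve except at finitely many cusps and double points.

**Step 1: passing to the jet space.** Identify $A$ with $\mathbb R^2\setminus\{0\}$, and write points of $S^*\mathbb R^2$ as $(x,q)$, with $q$ a unit vector. The hodograph map
$$(x,q)\mapsto\big(q,\ \langle x,q^\perp\rangle,\ \langle x,q\rangle\big)$$
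is a contactomorphism onto $J^1S^1$. It takes the fiber over $x$ to $j^1\langle x,\cdot\rangle$. In particular it takes the fiber over $0$ to $j^10$. It takes the outward conormal of the unit circle to $j^11$.

By Proposition 3.1.1, $r(V)=0$. So a standard core over the unit circle is isotopic to the outward conormal, inside the torus over that circle. The contact framing of the conormal is the fiber direction. Since $\operatorname{tw}(X)=0$, it follows that $X$ and $j^11$, with their contact framings, are isotopic as framed knots in the complement of $j^10$. By (J1), the link $j^10\sqcup X$ is Legendrian isotopic to $j^10\sqcup j^1\epsilon$ for some $\epsilon=\pm1$.

**Step 2: a function which separates the ends.** Choose a generating family $F$ for $X$, by (J2). For $x\in\mathbb R^2$ put
$$c_i(x)=c_i\big(F(q,\eta)-\langle x,q\rangle\big),\qquad i=0,1 .$$
These functions are continuous. The critical points of $F-\langle x,q\rangle$ with value zero correspond to the points of $X$ over $x$. Hence $c_i$ can vanish only on the front of $X$.

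By (J3), the functions $c_0(x)+|x|$ and $c_1(x)-|x|$ are bounded. So $c_0<0<c_1$ near infinity.

We claim that $c_0(0)$ and $c_1(0)$ both have the sign of $\epsilon$. Follow the isotopy of Step 1 with generating families $F_t^0$ and $F_t^1$ for the two components, starting from $0$ and $F$. The components remain disjoint, so zero is never a critical value of $F^1_t(q,\eta)-F^0_t(q,\eta')$. Thus its two minimax values keep their signs. At the end of the isotopy its only critical value is $\epsilon$. This proves the claim.

Put $c=c_0$ if $\epsilon=1$, and $c=c_1$ if $\epsilon=-1$. Then $c$ is positive near one end of $A$ and negative near the other.

**Step 3: following a crossing line.** Let $x(t)$ be a positive crossing line. Since $X$ is compact, we may perturb the line to miss the cusps and double points, while keeping $\langle q,\dot x(t)\rangle>0$ whenever $(x(t),q)\in X$.

Suppose that $c(x(t_0))=0$. There is exactly one point $(x(t_0),q_0)$ of $X$ over $x(t_0)$, and $X$ is not tangent to the fiber there. So $F-\langle x(t_0),q\rangle$ has exactly one critical point of value zero, and that point is nondegenerate. For $t$ near $t_0$, its continuation is the only critical point with value near zero. By continuity $c(x(t))$ is the value at this critical point. Therefore
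$$\frac{d}{dt}\,c(x(t))\Big|_{t=t_0}=-\langle \dot x(t_0),q_0\rangle<0 .$$

Thus $c(x(t))$ can never pass from negative to positive values. The line must start at the end of $A$ where $c$ is positive. ∎

## 4 Foliations of the annulus

We return to the flow. For $g\in\pi_1\widehat N$, let $\bar g$ be its image in $\pi_1M$.

### 4.1 Constructing the annulus

**Proposition 4.1.1.** *Suppose that $\bar g$ has no fixed point in $\mathcal O$. Then $A=P/\langle g\rangle$ is an open annulus, and each of $\mathcal F^s,\mathcal F^u$ has a leaf which projects to a crossing line in $A$.*

*Proof.* By (F1) and (2.1), no nonzero power of $\bar g$ preserves a leaf in $\mathcal O$. So no nonzero power of $g$ preserves a leaf in $P$.

Let $\mathcal F$ be either foliation of $P$. Its leaf space is a simply connected 1–manifold, possibly non-Hausdorff. A fixed point free homeomorphism of such a space has a nonempty axis [F4]. That is, there is a leaf $\ell$ which separates $g^{-1}\ell$ from $g\ell$.

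Put $\ell_n=g^n\ell$, and let $H_n$ be the component of $P\setminus\ell_n$ which contains $\ell_{n-1}$. Then $\overline{H_n}\subset H_{n+1}$ and $gH_n=H_{n+1}$.

We claim that $\bigcup_nH_n=P$. Suppose not. The frontier of this union is a nonempty $g$–invariant union of leaves. It contains infinitely many leaves, since no power of $g$ preserves one. Every neighborhood of a frontier point meets $\ell_n$ for all large $n$.

Each leaf in $P$ maps homeomorphically onto a regular leaf or an open prong in $\mathcal O^\circ$. Distinct frontier leaves have distinct images. To see this, suppose that frontier points $z,z'$ lie over the same point of $\mathcal O^\circ$, and take a small foliation chart around that point. For large $n$, the leaf $\ell_n$ meets the lifts of the chart at both $z$ and $z'$. But $\ell_n$ maps injectively, and its image meets the chart in a single plaque. So the two lifts coincide, and $z=z'$.

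A leaf in $\mathcal O$ has only finitely many prongs. We have therefore found infinitely many leaves in $\mathcal O$ which are limits of a single sequence of leaves. This contradicts (F2), and proves the claim.

The same argument applies to $g^{-1}$. So the strips between $\ell_n$ and $\ell_{n+1}$ form a locally finite tiling of $P$, and $g$ acts freely and properly discontinuously. The quotient $A$ is an orientable surface with fundamental group $\mathbb Z$, hence an open annulus.

The image of $\ell$ is a properly embedded line whose complement is the image of one open strip, and so is connected. A proper line which returns to the end it came from separates $A$. Therefore the image of $\ell$ is a crossing line. ∎

### 4.2 Comparing $X_+$ with $X_-$

**Proposition 4.2.1.** *If a straight balanced knot in $\widehat N$ represents $g$, then $\bar g$ fixes a point of $\mathcal O$.*

*Proof.* Suppose not. Let $A$ be the annulus of Proposition 4.1.1, with its stable and unstable crossing lines $\ell^s$ and $\ell^u$, oriented by $E^s$ and $E^u$. The manifold $V=\widetilde N/\langle g\rangle$ is a trivial $\mathbb R$–bundle over $A$. By Proposition 2.2.2, the maps $j_\pm$ identify $(V,\xi_\pm)$ with sectors $V_\pm\subset S^*A$.

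Lift the two Legendrian representatives, and the framed isotopy between them, to $V$. Call the closed lifts $X_+$ and $X_-$.

We first check that they are cores. The knot $X_+$ generates $\pi_1V$. It lies in the interior of a compact solid torus $V_0$, a tubular neighborhood of a standard core, whose complement in $V$ is a collar. The exterior of $X_+$ in $V_0$ is irreducible, has two boundary tori, and by straightness has fundamental group $\mathbb Z^2$. So it is $T^2\times I$. Hence $X_+$ is a core, and so is $X_-$.

The standard framing is the same for $V_+$ and $V_-$, since in both cases it is given by the flow direction. The two contact structures induce opposite orientations on $V$. As $X_+$ and $X_-$ are isotopic as framed knots,
$$\operatorname{tw}(X_+)+\operatorname{tw}(X_-)=0 .$$
By Proposition 3.1.1 neither term is positive. So both vanish, and Proposition 3.2.1 applies to both sectors.

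The line $\ell^s$ is positive for both sectors. By (2.2), $\ell^u$ is positive for one of them, so $\ell^u$ starts at the same end as $\ell^s$. The reverse of $\ell^u$ is positive for the other, so it too starts at the same end as $\ell^s$. This is impossible, because $\ell^u$ joins the two different ends of $A$. ∎

**Proposition 4.2.2.** *Every closed orbit in $\widehat N$ is straight and balanced.*

*Proof.* A closed orbit is Legendrian for both $\xi_+$ and $\xi_-$. The two structures are transverse along it, so they give it the same framing.

Its class $g$ generates the stabilizer of a point $z\in P$. The preimage in $\widetilde N\cong P\times\mathbb R$ of its closed lift to $\widetilde N/\langle g\rangle$ is the line $\{z\}\times\mathbb R$. The complement of this line has fundamental group $\mathbb Z$, on which $g$ acts trivially because it preserves the orientation of $P$. So the complement of the closed lift has fundamental group $\mathbb Z^2$. ∎

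## 5 The proofs of the theorems

### 5.1 The contact pair determines the flow

*Proof of Theorem 3.* Let $f_+$ and $f_-$ be diffeomorphisms of $\widehat N$, isotopic to the identity, which take $\xi'_+$ to $\xi_+$ and $\xi'_-$ to $\xi_-$ respectively.

Let $\gamma$ be a nonsingular closed orbit of $\phi'$, and let $K$ be a component of its preimage in $\widehat N$. By Proposition 4.2.2 and its proof, $K$ is straight, and is Legendrian for $\xi'_+$ and $\xi'_-$ with a common framing. The knots $X_\pm=f_\pm(K)$ are then Legendrian for $\xi_\pm$, and both are isotopic to $K$ as framed knots. So $K$ is balanced for the pair $(\xi_+,\xi_-)$.

By Proposition 4.2.1, a nonzero power of $[\gamma]\in\pi_1M$ lies in $\mathcal P(\phi)$. By (2.1), so does $[\gamma]$. The singular orbits are common to the two flows. Hence $\mathcal P(\phi')\subset\mathcal P(\phi)$, and equality follows by symmetry. Theorem 1 completes the proof. ∎

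*Proof of Theorem 4(a).* Let $\widehat N$ be the cover of $M$ associated to $H_1(M;\mathbb Z/2)$. It is closed and hyperbolic. Each Anosov flow on $M$ gives a positive and a negative cooriented contact structure on $\widehat N$, and both are tight by Proposition 2.2.2. Apply Theorem 2(a) to $\widehat N$ with each of its orientations. Only finitely many pairs of isotopy classes occur, and by Theorem 3 each pair accounts for at most one equivalence class of flows. ∎

### 5.2 Flows with prescribed singular orbits

**Proposition 5.2.1.** *Fix a nonempty link $\Sigma\subset M$ with hyperbolic complement, and a multicurve $d$ on the boundary of its neighborhood. Up to equivalence, only finitely many pseudo-Anosov flows have singular link $\Sigma$ and degeneracy curves $d$.*

*Proof.* Let $\widehat N$ be the cover associated to $H_1(N;\mathbb Z/2)$. By Theorem 3 it is enough to show that the structures $\xi_+$, and likewise the structures $\xi_-$, fall into finitely many isotopy classes on $\widehat N$. They are tight. We verify the other hypotheses of Theorem 2(b).

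**The ends.** In the model, the radial field $u\partial_u+s\partial_s$ preserves $\xi_\pm$. It is transverse to the tori $\lambda^{2t}u^2+\lambda^{-2t}s^2=\text{const}$, and is complete in the direction of the singular orbit. So each end of $\widehat N$ is half of an $\mathbb R$–invariant neighborhood of a convex torus.

The dividing set is given by $\lambda^tu\pm c\lambda^{-t}s=0$. It meets every second quadrant, and so is isotopic to the preimage of $d$. Invariant contact structures with the same signed dividing set are isotopic through invariant structures [Gi]. Hence, after an isotopy, we may assume that outside a fixed compact core of $\widehat N$ our contact structure is one of finitely many fixed structures.

**Giroux torsion.** Suppose that $\widehat N$ contains a copy of $T^2\times[0,2\pi]$ with the structure $\ker(\cos\theta\,dx+\sin\theta\,dy)$. For every slope, some torus $T^2\times\{\theta\}$ contains a Legendrian curve of that slope with twisting zero relative to the torus. By tightness these tori are incompressible. Since $\widehat N$ is hyperbolic, they are peripheral.

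Choose the slope $\mu$ of a lifted meridian of $\Sigma$. The element $\mu$ acts on $P$ as a deck transformation of $P\to\mathcal O^\circ$. So $A=P/\langle\mu\rangle$ is an annulus, and $\widetilde N/\langle\mu\rangle$ is a sector $V$ over it. A small meridian in a disc transverse to the flow lifts to a standard core, and its standard framing is that of the peripheral torus. Our Legendrian curve therefore lifts to a core with $\operatorname{tw}=0$.

On one circuit around a $p$–pronged singularity, the foliations turn through an angle $p\pi$ relative to the tangent of the circle. So $r(V)\neq0$, which contradicts Proposition 3.1.1. Thus the torsion is zero.

By Theorem 2(b), our contact structures form finitely many classes up to diffeomorphisms of $\widehat N$. By the theorems of Mostow, Prasad and Waldhausen, $\widehat N$ has only finitely many isotopy classes of diffeomorphisms. The proposition follows. ∎

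### 5.3 The set of singular links is finite

We use a theorem of Gabai [Ga]: a closed orientable atoroidal 3–manifold contains finitely many branched surfaces which between them carry, up to isotopy and splitting of leaves, every nowhere dense essential lamination. As we recall, Barthelmé, Tsang and Zung also control singular orbits by means of branched surfaces, and we claim no novelty for the next statement.

**Proposition 5.3.1.** *Up to isotopy, only finitely many pairs $(\Sigma,d)$ with $M\setminus\Sigma$ hyperbolic arise from pseudo-Anosov flows on $M$.*

*Proof.* Assume $\Sigma\ne\emptyset$. Split the stable foliation along its singular leaves to obtain a nowhere dense essential lamination $\Lambda$. A $p$–pronged orbit is the core of a complementary region $C$ which is an ideal $p$–gon bundle over the circle. The boundary leaves of these regions are annuli. Their cores, framed by the leaves, form a framed link isotopic to $d$ with its torus framing.

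Add all branched subsurfaces to Gabai's list. We may then assume that $\Lambda$ is fully carried by a member $B$ of the list, and that the horizontal boundary $\partial_h$ of a fibered neighborhood of $B$ lies in $\Lambda$.

Let $F$ be a boundary leaf of $C$, and let $F_0$ be the compact part of $F$ where $\partial_h$ faces $C$. From each point of $F\setminus F_0$, an interval of the fibered neighborhood runs across $C$ to a boundary leaf. Near an end of $F$, these intervals cross the corresponding cusp.

Since $p\geq3$, the two ends of $F$ are joined in this way to different sides of the universal cover of $C$. A component of $F\setminus F_0$ containing both ends would have connected preimage in the universal cover of $F$, and so would be joined to a single side. Hence $F_0$ separates the two ends, and some boundary curve of $F_0$ is a core of $F$.

It follows that $d$ is isotopic, as a framed link, to a union of boundary curves of $\partial_h$. There are finitely many such framed links.

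To recover $(\Sigma,d)$, choose one curve of $d$ for each component of $\Sigma$. There are finitely many ways to do this. The resulting link $d'$ is obtained from $\Sigma$ by cabling some of its components. The JSJ decomposition of the exterior of $d'$ consists of the hyperbolic exterior of $\Sigma$ together with cable spaces. By its uniqueness, $d'$ determines $\Sigma$ up to isotopy. The slope of $d$ is given by the Seifert fibers on the cabled components, and by the framing on the others. The number of curves of $d$ is bounded. ∎

*Proof of Theorem 4(b).* By Proposition 5.3.1 we may isotope each flow so that its singular link and degeneracy curves come from a finite list. Proposition 5.2.1 applies to each member of the list with $\Sigma\neq\emptyset$, and part (a) covers the case $\Sigma=\emptyset$. ∎

## 6 Open problems

(1) Remove the hypothesis on $M\setminus\Sigma$ from Theorem 4(b). Theorem 3 does not need it. However, when the complement has essential tori, Theorem 2(b) controls $\xi_+$ and $\xi_-$ only up to two diffeomorphisms, and these may differ by Dehn twists along the tori. One would have to bound this relative twisting.

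(2) Prove finiteness for Anosov flows on toroidal manifolds. The same relative twisting appears there. In addition, (F2) can fail, and Theorem 1 needs modification.

(3) Which pairs of tight contact structures come from an Anosov flow? Propositions 4.2.1 and 4.2.2 suggest that the answer should be expressed in terms of their balanced knots.

(4) Find an explicit bound in Theorem 4(a), in terms of a triangulation of $M$.
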